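\documentclass[11pt]{amsart}
\usepackage{amssymb, amsfonts, amsthm, amsmath, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ttz}{\theta^3_H}

\title{CW structures on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that a topological four-manifold is homeomorphic to a CW complex if and only if it is smoothable. In particular, the $E_8$-manifold is not a CW complex, and four is the only dimension in which a closed manifold can fail to be one. It follows that the $\mathrm{Pin}(2)$-equivariant correction terms are preserved by every topological homology cobordism that has a CW structure.
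\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Using $\mathrm{Pin}(2)$-equivariant Seiberg-Witten Floer homology and the reduction of Galewski-Stern \cite{GS} and Matumoto \cite{Matumoto}, Manolescu \cite{ManolescuPin} found closed manifolds with no triangulation in every dimension $n\geq 5$. In dimension four, such manifolds were known from the work of Freedman \cite{Freedman} and Casson \cite{AM}. In both cases the obstruction is found in the links of a triangulation, and is measured by invariants of homology three-spheres.

One may ask for less than a triangulation, namely for a CW structure. Manifolds of dimension at most three are triangulable. Closed manifolds of dimension at least five have handle decompositions and are CW complexes, by Kirby-Siebenmann \cite{KS} and Quinn \cite{Quinn}. Whether every four-manifold is a CW complex has remained open; see \cite[Appendix]{Hatcher} and \cite{ManolescuLectures}. The arguments for triangulations do not apply, because the attaching maps of a CW complex are merely continuous. Cells may be wildly embedded, and points need not have links.

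We answer this question by determining which four-manifolds are CW complexes. Manifolds may have boundary, and nothing is assumed about the attaching maps.

\begin{thm}\label{thm:main}
A topological four-manifold is homeomorphic to a CW complex if and only if it admits a smooth structure.
\end{thm}

Thus, for a four-manifold, the existence of a CW structure, a triangulation, a handle decomposition and a smooth structure are all equivalent. The theorems of Rokhlin and Donaldson \cite{Donaldson} now give examples.

\begin{cor}\label{cor:e8}
Freedman's closed simply connected manifolds with intersection forms $E_8$ and $E_8\oplus E_8$ are not homeomorphic to CW complexes. Neither is any closed four-manifold with nonzero Kirby-Siebenmann invariant.
\end{cor}

Let $\ttz$ be the smooth homology cobordism group of integral homology three-spheres. In \cite{Stoffregen}, Stoffregen studied the correction terms that Borel homology extracts from Manolescu's spectrum, and reduced them to the six maps $\alpha,\beta,\gamma,\delta,\underline{\delta},\overline{\delta}\colon \ttz\to\Z$. Topological homology cobordisms do not preserve these, since every homology sphere bounds a contractible topological manifold \cite{Freedman}. By Theorem \ref{thm:main}, a cell structure is enough to restore their invariance.

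\begin{cor}\label{cor:cobordism}
Let $W$ be a topological homology cobordism between integral homology three-spheres $Y_0$ and $Y_1$. If $W$ is homeomorphic to a CW complex, then $[Y_0]=[Y_1]$ in $\ttz$. In particular, if one of $\alpha,\beta,\gamma,\delta,\underline{\delta},\overline{\delta}$ is nonzero on $Y$, then no contractible manifold with boundary $Y$ is a CW complex.
\end{cor}

We deduce Theorem \ref{thm:main} from a statement that is better suited to induction.

\begin{thm}\label{thm:cylinder}
Let $Z$ be a compact smooth four-manifold, $N$ a union of components of $\partial Z$, and $f\colon N\to K$ a continuous map to a finite CW complex of dimension at most three. If $M=Z\cup_f K$ is a topological four-manifold containing $K$ in its interior, then $M$ is smoothable.
\end{thm}

The idea is to remove the cells of $K$ one at a time, from the top dimension down, and to attach a handle to $Z$ for each. This is possible when $f$ is a sphere bundle over the cell being removed. Because $N$ is a three-manifold, we can show that $f$ is always close to such a bundle, except at a discrete set of points in a $2$-cell. At those points the cell is knotted, and we push the knots out to the $1$-skeleton. The proof uses the Poincar\'e conjecture \cite{Perelman}, \cite{MT}, but no Floer theory. It also applies to certain homology manifolds; see Theorem \ref{thm:mainunder}.

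The closest earlier work is that of Lacher-Wright \cite{LW} and Bryant-Lacher \cite{BL} on mapping cylinder neighborhoods of three-manifolds and of graphs in four-manifolds, together with the work of McMillan \cite{McMillan} and Wright \cite{Wright} on acyclic subsets and acyclic maps of three-manifolds. Our treatment of cells of dimensions one and three is close to theirs, and the compression argument in Lemma \ref{lem:core} adapts McMillan's. The approximation of maps from three-manifolds by bundle projections was studied by Husch \cite{Husch}. What we add is the analysis of $2$-cells, and an induction that passes from one skeleton to the next when the attaching maps are arbitrary.

\subsection*{Organization}
In Section \ref{sec:2} we define admissible presentations and give the operations by which we change them. In Section \ref{sec:cells} we study $f$ over a single cell. The three-dimensional input for Theorem \ref{thm:cylinder} consists of Propositions \ref{prop:odd} and \ref{prop:two}. In Subsection \ref{subsec:main} we carry out the induction and prove the theorems above.

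\section{Presentations}\label{sec:2}

\subsection{Admissible presentations}
Manifolds are second countable, and homology has integer coefficients unless we say otherwise. Three-manifolds carry their PL structure \cite{Moise}, and their submanifolds are PL. For a map $f\colon N\to K$ we write $\Cyl(f)$ for the mapping cylinder, with points $[x,t]$ for $t\in[0,1]$, where $[x,0]=f(x)\in K$.

\begin{defn}\label{def:pres}
A \emph{presentation} is a space $X=Z\cup_f K$, where $Z$ is a compact smooth four-manifold, $K$ is a finite CW complex of dimension at most three, and $f\colon N\to K$ is a map defined on a union $N$ of components of $\partial Z$. Put $\partial X=\partial Z-N$. The presentation is \emph{admissible} if every $p\in X-\partial X$ satisfies:
\begin{enumerate}[({A}1)]
\item $H_*(X,X-p)\cong H_*(\R^4,\R^4-0)$.
\item Every neighborhood $O$ of $p$ contains a neighborhood $O'$ of $p$ such that all loops in $O'-p$ are null-homotopic in $O-p$.
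\end{enumerate}
\end{defn}

Both conditions hold at interior points of a four-manifold. The space $X$ is a compact finite-dimensional ANR, and we give it a metric. Fix a closed collar $\mathcal{C}$ of $\partial X$ and a disjoint collar $N\times[0,1]$ of $N$. Then
\[X=Z_0\cup \Cyl(f),\]
where $Z_0\cong Z$ is the complement of $N\times[0,1)$ in $Z$. The collar $\mathcal{C}$ is kept throughout: all maps and homotopies between presentations will be the identity on it.

A map $\Psi\colon X'\to X$ is an \emph{$\epsilon$-equivalence} if there are a map $\Psi'\colon X\to X'$ and homotopies $\Psi\Psi'\simeq \mathrm{id}$ and $\Psi'\Psi\simeq\mathrm{id}$ such that the tracks of the first, and the $\Psi$-images of the tracks of the second, have diameter less than $\epsilon$. By uniform continuity, the composite of a given $\epsilon$-equivalence $X'\to X$ with a sufficiently fine equivalence $X''\to X'$ is a $2\epsilon$-equivalence.

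We will use the four-dimensional case of the Chapman-Ferry approximation theorem, once, at the very end.

\begin{thm}[\cite{CF}, \cite{FW}]\label{thm:alpha}
Let $M$ be a closed topological four-manifold with a metric. For every $\eta>0$ there is $\epsilon>0$ such that every $\epsilon$-equivalence from a closed topological four-manifold to $M$ is within $\eta$ of a homeomorphism.
\end{thm}

For the rest of the paper, $X=Z\cup_fK$ is an admissible presentation, $e$ is an open cell of $K$ of maximal dimension $k$, and $K'=K-e$. We identify $e$ with the open unit ball of $\R^k$ by a characteristic map $\Phi\colon D^k\to K$. The set $e$ is open in $K$, so $Q=f^{-1}(e)$ is a three-manifold, and $f\colon Q\to e$ is proper. For $U\subset e$ we write $Q_U=f^{-1}(U)$. If $U$ is open, then
\[\widehat{U}=U\cup\big(Q_U\times(0,1)\big)\]
is an open subset of $X$ that deformation retracts to $U$. By a \emph{ball} in $e$ we mean an open subset homeomorphic to $\R^k$.

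\begin{lem}\label{lem:homology}
The manifold $Q$ is orientable. For every ball $U\subset e$, the manifold $Q_U$ has the homology of $S^{3-k}$, and $Q_U\to Q$ is a homology isomorphism. For $p\in U$, the space $\widehat{U}-p$ is simply connected.
\end{lem}
\begin{proof}
By (A1), $\widehat U$ is a contractible ANR homology four-manifold. It is therefore orientable and satisfies Poincar\'e duality \cite[Chapter V]{Bredon}. Since $\widehat U-U=Q_U\times(0,1)$, we see that $Q$ is orientable, and that
\[\tilde H_{i-1}(Q_U)\cong H_i(\widehat U,\widehat U-U)\cong H_c^{4-i}(U),\]
naturally for inclusions of balls. This gives the homological statements.

By (A2), there is a connected open neighborhood $O'\subset \widehat U$ of $p$ such that loops in $O'-p$ contract in $\widehat U-p$. Both $O'-p$ and $\widehat U-p$ are connected, by (A1). Van Kampen's theorem for the cover $\{\widehat U-p,O'\}$ then exhibits $\pi_1(\widehat U-p)$ as a retract of $\pi_1(\widehat U)=1$.
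\end{proof}

In particular, $f$ maps $Q$ onto $e$. For $k\leq 2$, the preimage of a point or of a closed round or polygonal disk is connected, being a nested intersection of compact connected sets. For $k=3$, the manifold $Q$ has two components $Q^\pm$, and each $Q_U\cap Q^\pm$ is acyclic.

\subsection{Changing a presentation}
Our first operation perturbs $f$ over $e$. We call $g\colon Q\to e$ a \emph{$\rho$-approximation} to $f$, for $0<\rho<\frac12$, if
\[|g(x)-f(x)|<\rho\,(1-|f(x)|)\quad\text{for all } x\in Q.\]
Such a $g$ is proper. Since $\Phi$ is uniformly continuous, $g$ extends continuously to $N$ by setting $g=f$ outside $Q$.

\begin{lem}\label{lem:perturb}
For every $\epsilon>0$ there is $\rho>0$ with the following property. If $g$ is a $\rho$-approximation whose open cylinder $e\cup_g(Q\times[0,1))$ is a four-manifold without boundary, then $X'=Z\cup_gK$ is admissible, and there is an $\epsilon$-equivalence $X'\to X$.
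\end{lem}
\begin{proof}
Let $f_s=(1-s)f+sg$ on $Q$, and $f_s=f$ on $N-Q$. Let $\tau=\rho(1-|f|)$ on $Q$, and $\tau=0$ on $N-Q$. Both are continuous. Define $\Psi\colon X'\to X$ to be the identity on $K$ and on $Z_0$, and put
\[\Psi[x,t]=\begin{cases} f_{1-t/\tau(x)}(x) & 0<t\leq\tau(x),\\ [x,\,2t-2\tau(x)] & \tau(x)\leq t\leq 2\tau(x),\\ [x,t] & t\geq 2\tau(x).\end{cases}\]
Define $\Psi'\colon X\to X'$ in the same way, with the homotopy $f_s$ reversed.

On the segment $\{x\}\times[0,2\tau(x)]$, the composite $\Psi\Psi'$ runs along the path $s\mapsto f_s(x)$, returns along it, and then runs along the segment. Cancelling the detour and reparametrizing gives a homotopy $\Psi\Psi'\simeq\mathrm{id}$, and likewise $\Psi'\Psi\simeq \mathrm{id}$. Measured in $X$, each track lies in the union of one such path and one such segment. The diameters of these sets tend to zero with $\tau(x)$. So the homotopies are continuous, and $\Psi$ is an $\epsilon$-equivalence for small $\rho$.

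The maps and homotopies fix $K'$ pointwise and preserve its complement. Hence they fix each $p\in K'$ and preserve the complement of $p$, and so (A1) and (A2) at $p$ pass from $X$ to $X'$. All other points of $X'$ are manifold points.
\end{proof}

The next lemma rewrites a mapping cylinder over a mapping cylinder as a single mapping cylinder. Some care is needed, because a product structure over an open cell need not extend to its frontier.

\begin{lem}\label{lem:corner}
Let $1\leq k\leq 3$, let $\phi\colon S^{k-1}\to L$ be a map to a compact metric space, and write the points of $J=\Cyl(\phi)$ as $[u,r]$. Let $H$ be a compact metric space, and let $g\colon H\to J$ be a map which over $S^{k-1}\times(0,1]$ is a product projection with fiber $S^{3-k}$. Let
\[Y=(H\times\{1\})\cup (S^{k-1}\times D^{4-k})\subset\Cyl(g),\]
where the second set is the part of $\Cyl(g)$ over $S^{k-1}\times\{1\}$. Then $\Cyl(g)$ is the mapping cylinder of a map $Y\to L$, in such a way that the segments $\{u\}\times[0,1]$ of $J$ are cylinder lines.
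\end{lem}
\begin{proof}
The two cylinder coordinates give a map $(r,t)\colon\Cyl(g)\to[0,1]^2$. We have $L=\{r=t=0\}$ and $Y=\{\max(r,t)=1\}$. For $0<s\leq 1$, define
\[\gamma_s(1,t)=(s,st),\qquad \gamma_s(r,1)=\big(\min(r,s\sqrt r),\,s\big).\]
Then $\gamma_s$ is a homeomorphism from $\{\max(r,t)=1\}$ to $\{\max(r,t)=s\}$ in the square, and $\gamma_1$ is the identity.

Define $\Theta\colon Y\times(0,1]\to\Cyl(g)-L$ by changing $(r,t)$ to $\gamma_s(r,t)$. Where $r>0$ we keep the coordinates in $S^{k-1}$ and $S^{3-k}$ fixed, and where $r=0$ we keep the point of $H$ fixed. This is a bijection, and it is plainly continuous where $r>0$. It is also continuous where $r=0$, because $\Theta([x,1],s)=[x,s]$ whenever $r(x)\leq s^2$.

The retraction $\pi\colon \Cyl(g)\to J\to L$ is constant on each path $\Theta(y,\cdot)$. By compactness, points with $\max(r,t)=s$ are uniformly close to their images under $\pi$ as $s\to0$. So $\Theta$ extends to a continuous bijection $\Cyl(\pi|_Y)\to\Cyl(g)$, which is a homeomorphism.
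\end{proof}

\begin{prop}\label{prop:remove}
If $f\colon Q\to e$ is a product projection with fiber $S^{3-k}$, then $X$ has a presentation $Z'\cup_{f'}K'$.
\end{prop}
\begin{proof}
Let $D\subset e$ be the closed ball of radius $\frac12$. The part of $\Cyl(f)$ over $D$ is $D\times D^{4-k}$, which is a handle attached to $Z_0$. Let $Z'$ be the union of $Z_0$ and this handle. The attaching map may be isotoped to a smooth one, since it takes values in a three-manifold \cite{Moise}. So $Z'$ is smoothable. If $k=0$ we are done. Otherwise $K-\intr D$ is the mapping cylinder of $\Phi\colon S^{k-1}\to K'$. By Lemma \ref{lem:corner}, the closure of $X-Z'$ is the mapping cylinder of a map from $\partial Z'-\partial X$ to $K'$.
\end{proof}

Our last operation is a standard shrinking argument.

\begin{lem}\label{lem:rays}
Let $T$ be a compact metric space and $L\subset T$ a closed set such that $W=T-L$ is a manifold of dimension $n=2$ or $4$. Let $a_1,a_2,\dots$ be arcs with $\diam a_i\to0$, each meeting $L$ exactly in one endpoint $x_i$. Suppose that the rays $a_i-x_i$ are disjoint and locally flat in $\intr W$. Then there is a map $c\colon T\to T$, equal to the identity on $L$ and outside a given neighborhood in $W$ of the rays, which sends $a_i$ to $x_i$ and restricts to a homeomorphism $W-\bigcup a_i\to W$.
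\end{lem}
\begin{proof}
The rays form a locally finite family of closed subsets of $W$. Each has a trivial normal bundle; for $n=4$ see \cite[Section 9.3]{FQ}. So we may choose disjoint closed neighborhoods $R_i\subset W$ with
\[(R_i,\,a_i-x_i)\cong\big(D^{n-1}\times[-1,\infty),\,\{0\}\times[0,\infty)\big).\]
We take them so thin that $R_i\cup\{x_i\}$ is compact and $\diam R_i\to0$. Then $R_i\cup\{x_i\}$ is a closed $n$-ball in which $a_i$ is a radius. This ball has a self-map, fixed on the boundary, which collapses $a_i$ to $x_i$ and is otherwise bijective. Let $c$ be this map on each ball and the identity elsewhere. It is continuous because $\diam R_i\to0$.
\end{proof}

\section{Maps to a Cell}\label{sec:cells}

\subsection{Neighborhoods of a fiber}
Until Subsection \ref{subsec:main} we assume that $k\geq1$. We first use (A2) to rule out connected summands of $Q$ that are concentrated near a fiber.

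\begin{lem}\label{lem:small}
Every $p\in e$ lies in a ball $V$ with the following property: every compact connected three-dimensional submanifold of $Q_V$ that is bounded by $2$-spheres is a punctured three-sphere.
\end{lem}
\begin{proof}
Let $C\subset Q$ be a compact submanifold that is a neighborhood of $f^{-1}(p)$. Choose finitely many loops generating the fundamental groups of the components of $C\times\{\frac12\}$. They contract in $\widehat e-p$, by Lemma \ref{lem:homology}. The contractions have compact image. So there are a round ball $V\ni p$ with $Q_{\overline V}\subset C$, and $0<t_0<\frac12$, such that they take place in
\[G=\widehat e-\{[x,t]\mid f(x)\in\overline V,\ t\leq t_0\}.\]

Let $B\subset Q_V$ be compact, connected and bounded by spheres. Then $B\times(t_0,1)$ is closed in $G$. Define a map $G\to B/\partial B$ by projecting $B\times(t_0,1)$ to $B$ and sending everything else to the base point. Loops in $B\times\{\frac12\}$ contract in $G$, so $\pi_1(B)\to\pi_1(B/\partial B)$ is trivial. This homomorphism is also injective, since $\partial B$ consists of spheres. So $B$ is simply connected, and the Poincar\'e conjecture finishes the proof.
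\end{proof}

We call a ball with this property \emph{small}. A ball contained in a small ball is small. If $k=2$ or $3$ and $V$ is small, then $H_2(Q_V)=0$. Every sphere in $Q_V$ then bounds a compact submanifold, so the components of $Q_V$ are irreducible.

We need Haken's finiteness theorem, in the following form; see \cite[Chapter III]{Jaco}.

\begin{thm}[Haken]\label{thm:haken}
Let $C$ be a compact, connected, orientable, irreducible three-manifold. There is an integer $h(C)$ such that, if $C$ is cut along disjoint closed two-sided incompressible surfaces of positive genus, then all but at most $h(C)$ of the pieces are products of a closed surface with an interval.
\end{thm}

Any compact subset of a connected, noncompact, irreducible three-manifold lies in the interior of a compact connected irreducible submanifold. Indeed, we may take a compact connected neighborhood and add the components of its complement that have compact closure.

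\begin{lem}\label{lem:core}
Let $V\subset e$ be a ball, $p\in V$, and $\Omega$ an irreducible component of $Q_V$. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item For some ball $V'$ with $p\in V'\subset V$, the inclusion $\Omega\cap Q_{V'}\to\Omega$ factors up to homotopy through a graph.
\item We have $k=2$, and $\Omega$ contains a compact connected submanifold $E$ whose boundary is a torus, incompressible in $E$, such that $H_1(\partial E;\Q)\to H_1(\Omega;\Q)$ is nonzero.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F=\Omega\cap f^{-1}(p)$. Choose a compact connected irreducible neighborhood $C_0\subset\Omega$ of $F$, and let $h=h(C_0)$. Since $f$ is proper, there are compact submanifolds $C_1,\dots,C_{h+2}$, which are neighborhoods of $F$, and balls $V_i\ni p$, such that
\[C_i\subset\Omega\cap Q_{V_i}\subset\intr C_{i-1}.\]
Write $C_i^0$ for these initial choices. We will modify the $C_i$ with $i\geq1$, keeping them nested and keeping the following two properties.
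\begin{enumerate}[(i)]
\item A class in $H_1(C_{i+1};\Q)$ that vanishes in $\Omega$ vanishes in $C_i$.
\item The inclusion $C_i^0\to\Omega$ factors up to homotopy through a space obtained from $C_i$ by attaching finitely many cells of dimension at most one.
\end{enumerate}
Property (i) holds initially, because $\Omega\cap Q_{V_{i+1}}\to\Omega$ is a homology isomorphism.

Let $\Sigma=\bigcup_{i\geq1}\partial C_i$. Suppose that $\partial C_i$ has a compressing disk in $C_0$ whose interior misses $\Sigma$. If the disk lies outside $C_i$, attach it to $C_i$ as a $2$-handle. Then the old $H_1(C_i)$ surjects onto the new one. If the disk lies inside $C_i$, cut $C_i$ along it. Then the new $H_1(C_i)$ injects into the old one, and the old $C_i$ is recovered up to homotopy by attaching a $1$-cell. In both cases the nesting, (i) and (ii) are preserved. After finitely many steps no such disk is left. By the usual innermost disk argument, every component of $\Sigma$ of positive genus is then incompressible in $C_0$.

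A sphere in $\Sigma$ bounds a ball in $C_0$, which contains no components of positive genus. If the sphere is innermost and lies in $\partial C_i$, we delete its ball from $C_i$ or add it to $C_i$, as appropriate. This also preserves the nesting, (i) and (ii). So we may assume that $\Sigma$ contains no spheres.

By Theorem \ref{thm:haken}, one of the $h+1$ layers $C_i-\intr C_{i+1}$, $1\leq i\leq h+1$, consists entirely of products. If $C_{i+1}$ is empty, then (ii) gives (a). Otherwise, let $E$ be a component of $C_i$ that meets $C_{i+1}$. Each component of $\partial E$ is one end of a product in the layer. The other end lies in $\partial C_{i+1}$, for otherwise the product would be all of $E$. Thus the image of $H_1(\partial E;\Q)$ in $H_1(E;\Q)$ comes from $C_{i+1}$, and by (i) it injects into $H_1(\Omega;\Q)$.

By Lefschetz duality, the rank of this image is the sum of the genera of the components of $\partial E$. It is positive, since $\partial E$ is nonempty and contains no spheres. But $b_1(\Omega)$ is $1$ if $k=2$, and $0$ otherwise. So $k=2$ and $\partial E$ is a single torus, which gives (b).
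\end{proof}

To pass from small balls to arbitrary open sets, we use a version of Smale's Vietoris theorem \cite{Smale}.

\begin{lem}\label{lem:lift}
Let $O\subset\R^k$ be open and connected, and let $q\colon E\to O$ be a surjective map from a manifold, such that the preimage of every ball is connected. Suppose that every point of $O$ lies in a ball $V$ for which $\pi_1(q^{-1}V)\to\pi_1(E)$ is trivial. Then $E$ is connected and $q_*\colon\pi_1(E)\to\pi_1(O)$ is an isomorphism.
\end{lem}
\begin{proof}
Given a finely subdivided path in $O$, choose points of $E$ over its vertices, and join consecutive points in the preimage of a tiny round ball. This proves connectedness and surjectivity. Now let $\ell$ be a loop in $E$, and finely triangulate a null-homotopy of $q\circ\ell$. In the same way, extend $\ell$ to a map of the $1$-skeleton into $E$. If the triangulation is fine enough, the boundary of each triangle is sent into one of the sets $q^{-1}V$. So the map extends over the disk.
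\end{proof}

\subsection{Cells of dimensions one and three}

\begin{prop}\label{prop:odd}
Let $k=1$ or $3$. For every $\rho$, the map $f$ has a $\rho$-approximation that is a product projection with fiber $S^{3-k}$.
\end{prop}
\begin{proof}
First let $k=3$. Let $p$ lie in a small ball $V$, and let $V'$ be as in Lemma \ref{lem:core}(a) for $\Omega=Q_V\cap Q^\pm$. The homomorphism $\pi_1(Q_{V'}\cap Q^\pm)\to\pi_1(Q_V\cap Q^\pm)$ factors through a free group. Its domain is perfect, so it is trivial. By Lemma \ref{lem:lift}, $Q_U\cap Q^\pm$ is simply connected for every ball $U$. Being acyclic, it is contractible. Thus the two proper maps $f\colon Q^\pm\to e$ are cell-like.

By Armentrout \cite{Armentrout} and Siebenmann \cite[Theorem A]{Siebenmann}, a proper cell-like map between three-manifolds without boundary can be approximated by homeomorphisms, to within any positive continuous function. Their hypothesis excluding fake cubes holds by the Poincar\'e conjecture. Applying this to $Q^+$ and $Q^-$ proves the case $k=3$.

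Now let $k=1$, and let $U$ be a small interval. We claim that $Q_U$ contains a $2$-sphere that is nonzero in homology. If not, every sphere in $Q_U$ bounds a compact submanifold, and $Q_U$ is irreducible. By Lemma \ref{lem:core}, some inclusion $Q_{V'}\to Q_U$ then factors through a graph. This is impossible, since the inclusion is an isomorphism on $H_2=\Z$.

Such a sphere separates $Q$, since $H_1(Q)=0$, and neither side is compact. The preimages of the two open half-lines on either side of $\overline U$ are connected, and they lie on opposite sides of the sphere when $\overline U\subset e$ is compact.

Choose a locally finite sequence of small intervals $U_i$, $i\in\Z$, with disjoint compact closures, in increasing order and tending to both ends of $e$. Choose a sphere $\Sigma_i\subset Q_{U_i}$ as above for each $i$. The region between $\Sigma_i$ and $\Sigma_{i+1}$ is compact, and lies over the convex hull of $U_i\cup U_{i+1}$. If the sequence is fine enough, this hull is small, so the region is $S^2\times[0,1]$. Projecting these products to the intervals between chosen points $y_i\in U_i$ gives a product projection $Q\to e$. For a fine enough sequence it is a $\rho$-approximation.
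\end{proof}

\subsection{Cells of dimension two}
In this subsection $k=2$. Fix a map $\theta\colon Q\to S^1$ that is an isomorphism on $H_1$. Call $p\in e$ \emph{knotted} if, for every ball $V\ni p$, the manifold $Q_V$ contains a submanifold $E$ as in Lemma \ref{lem:core}(b). Let $\mathcal{S}$ be the set of knotted points.

\begin{lem}\label{lem:knotted}
The set $\mathcal S$ is closed and discrete in $e$. For every connected open $O\subset e-\mathcal S$, the manifold $Q_O$ is connected, and
\begin{equation}\label{eq:pi1}
(f,\theta)_*\colon\pi_1(Q_O)\to\pi_1(O)\times\Z
\end{equation}
is an isomorphism.
\end{lem}
\begin{proof}
Let $V$ be small and let $E\subset Q_V$ be as in Lemma \ref{lem:core}(b). Then $\partial E$ is incompressible in $Q_V$. Otherwise it would compress to the outside, and $E$ together with a $2$-handle would be a compact submanifold bounded by a sphere. This submanifold would be a $3$-ball, whereas $\partial E$ carries a nonzero class in $H_1(Q_V;\Q)$.

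Let $D\subset V$ be a closed disk, and choose a compact connected irreducible $C\subset Q_V$ containing $Q_D$ in its interior. If $\intr D$ contains $m$ knotted points, then $C$ contains $m$ disjoint such submanifolds $E$. None is a product, since each has connected boundary. So $m\leq h(C)$ by Theorem \ref{thm:haken}. This proves the first claim.

If $p$ is not knotted, then Lemma \ref{lem:core}(a) holds for all sufficiently small balls $V\ni p$. The image of $\pi_1(Q_{V'})$ in a free group is free with cyclic abelianization, hence cyclic. So $\pi_1(Q_{V'})\to\pi_1(Q_V)$ factors through $H_1(Q_{V'})=\Z$, and kills the kernel of $\theta_*$.

Let $\widetilde Q\to Q$ be the infinite cyclic cover given by $\theta$. The preimage in $\widetilde Q$ of any ball of $e$ is connected, by Lemma \ref{lem:homology}. By the previous paragraph, Lemma \ref{lem:lift} applies to the part of $\widetilde Q$ over $O$. So this part is connected and $f_*$ maps $\ker\theta_*$ isomorphically to $\pi_1(O)$, which proves (\ref{eq:pi1}).
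\end{proof}

We refer to $(1,1)\in\pi_1(O)\times\Z$, with trivial first coordinate and $\theta_*=1$, as the \emph{fiber class}.

Let $U$ be a small ball and $D\subset U$ a closed round or polygonal disk, such that the open annulus $A=U-D$ misses $\mathcal S$. Then $\pi_1(Q_A)\cong\Z^2$. We call a torus $T\subset Q_A$ \emph{good} if $\pi_1(T)\to\pi_1(Q_A)$ is an isomorphism.

\begin{lem}\label{lem:tori}
There is a good torus in $Q_A$. Every good torus bounds a compact submanifold $H$ with $Q_D\subset H\subset Q_U$, and $\pi_1(H)\to\pi_1(Q_U)$ is an isomorphism. If $U$ misses $\mathcal S$, then $H$ is a solid torus.
\end{lem}
\begin{proof}
A sphere in $Q_A$ bounds a $3$-ball in $Q_U$. This ball cannot contain $Q_D$, since every neighborhood of a fiber carries $H_1(Q_U)$. As $Q_D$ is connected, the ball misses it. So $Q_A$ is irreducible. By the sphere theorem, $Q_A$ is homotopy equivalent to a torus.

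Let $C\subset Q_U$ be a compact submanifold containing $Q_D$ in its interior. Then $\partial C$ is nonzero in $H_2(Q_A;\Z/2)$, because $Q_U$ is connected and noncompact. Compressing $\partial C$ in $Q_A$, we obtain an incompressible component $T$ that is nonzero in $H_2(Q_A;\Z/2)$. It is not a sphere, so it is a torus, and $\pi_1(T)$ has finite index in $\Z^2$. Since $H_2(Q_U)=0$, the torus $T$ separates $Q_A$. Neither side is compact, so some proper line in $Q_A$ meets $T$ transversely in one point. Hence $[T]$ is primitive in $H_2(Q_A)=\Z$, the index is one, and $T$ is good.

Any good torus $T$ bounds a compact $H\subset Q_U$. It does not bound in $Q_A$, so $H$ meets, and therefore contains, the connected set $Q_D$. The group $\pi_1(Q_A)$ is the amalgam over $\pi_1(T)$ of the groups of the two sides of $T$ in $Q_A$. So both sides have fundamental group $\pi_1(T)$. One side is $Q_U-\intr H$, and van Kampen's theorem gives $\pi_1(H)\cong\pi_1(Q_U)$.

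Finally, $H$ is irreducible, because $T$ lies in no $3$-ball of $Q_U$. If $U$ misses $\mathcal S$, then $\pi_1(H)=\Z$ by (\ref{eq:pi1}), so $H$ is a solid torus.
\end{proof}

We now fix $\rho$, and choose a locally finite rectilinear triangulation of $e$, with $1$-skeleton $\Gamma$. We take it fine enough, and in general position, so that $\Gamma$ misses $\mathcal S$ and each triangle $\Delta$ has a convex open neighborhood $U_\Delta$ with the following properties:
\begin{itemize}
\item $U_\Delta$ is small, and $\diam U_\Delta<\rho(1-|y|)$ for all $y\in U_\Delta$.
\item $U_\Delta$ contains at most one knotted point, and any such point lies in a chosen closed triangle $D_\Delta\subset\intr\Delta$.
\end{itemize}
Put $A_\Delta=U_\Delta-D_\Delta$.

\begin{lem}\label{lem:graph}
There is a proper PL embedding $\iota\colon\Gamma\times S^1\to Q$ with the following properties. For each triangle $\Delta$, the torus $T_\Delta=\iota(\partial\Delta\times S^1)$ is good in $Q_{A_\Delta}$. For each vertex $v$ of $\Delta$, the circle $\iota(v\times S^1)$ represents the fiber class in $Q_{A_\Delta}$.
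\end{lem}
\begin{proof}
For each vertex $v$, choose concentric round disks $D_v\subset U_v$ centered at $v$, with $D_v$ closed and $U_v$ open. For each edge $\sigma=vw$, shorten $\sigma$ slightly at both ends, so that it ends in $\intr D_v$ and $\intr D_w$. Let $U_\sigma$ be a very thin open metric neighborhood of the shortened edge, and let $D_\sigma\subset U_\sigma$ be a thinner closed polygonal neighborhood. Put $A_v=U_v-D_v$ and $A_\sigma=U_\sigma-D_\sigma$. We arrange that:
\begin{itemize}
\item the $U_v$ are pairwise disjoint, and so are the $U_\sigma$;
\item $U_\sigma$ meets $U_u$ only if $u$ is an endpoint of $\sigma$;
\item $U_v$ and $U_\sigma$ lie in $A_\Delta$ whenever $\Delta$ contains $v$ or $\sigma$, respectively.
\end{itemize}
For $v\in\sigma$, the set $A_v\cap A_\sigma$ consists of two disks, and neither $A_\sigma\cap U_v$ nor $A_\sigma-D_v$ contains a loop that is essential in $A_\sigma$.

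Choose good tori $T_v\subset Q_{A_v}$ and $T_\sigma\subset Q_{A_\sigma}$ in general position. Let $H_v$ be the solid torus bounded by $T_v$. A component of $T_v\cap T_\sigma$ lies over a disk in $A_v\cap A_\sigma$. So it represents the same multiple of the fiber class on both tori. It is therefore either trivial on both, or plus or minus the fiber class on both. In the second case we call it \emph{vertical}.

If $v\in\sigma$, then $T_v\cap T_\sigma$ contains a vertical curve. Otherwise, removing from $T_\sigma$ the disks bounded by the intersection curves leaves a connected subsurface that carries $\pi_1(T_\sigma)$ and misses $T_v$. This subsurface lies either inside $H_v\subset Q_{U_v}$ or outside $H_v\supset Q_{D_v}$. Its image under $f$ then lies in $A_\sigma\cap U_v$ or in $A_\sigma-D_v$. This contradicts the surjectivity of $\pi_1(T_\sigma)\to\pi_1(A_\sigma)$.

Next we remove the trivial curves. Take a trivial curve of $T_v\cap\bigcup_\sigma T_\sigma$ that is innermost on $T_v$. Replace the disk that it bounds in the relevant $T_\sigma$ by a parallel copy of the disk that it bounds in $T_v$, pushed off $T_v$. This reduces the number of intersection curves, retains all vertical curves, and keeps the tori $T_\sigma$ embedded and disjoint. Each $T_\sigma$ is changed finitely many times. For $\sigma=vw$, it remains over the simply connected set $U_v\cup U_\sigma\cup U_w$.

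Now $T_\sigma$ meets each of $T_v$ and $T_w$ in a nonempty family of vertical curves, all parallel on $T_\sigma$. So there is an annulus $B_\sigma\subset T_\sigma$ running from $T_v$ to $T_w$, with interior disjoint from both. Its interior misses $H_v$ and $H_w$, since these solid tori are disjoint. It misses every other $H_u$ because it does not lie over $U_u$. The annuli $B_\sigma$ are pairwise disjoint.

The curves in which these annuli meet $T_v$ are disjoint, and each generates $\pi_1(H_v)$. Hence there is a product structure $H_v=D^2\times S^1$ in which they have the form $\{\mathrm{pt}\}\times S^1$. Extend each annulus radially to the core of $H_v$. The union of the extended annuli is a circle bundle over $\Gamma$. It is oriented by $\theta$, hence trivial, and this defines $\iota$.

The core of $H_v$ lies over $U_v$, and so represents the fiber class. The annulus over $\sigma=vw$ lies over $U_v\cup U_\sigma\cup U_w$. Therefore $f\circ\iota$, restricted to $\partial\Delta\times\{\mathrm{pt}\}$, is homotopic in $A_\Delta$ to the inclusion of $\partial\Delta$. By (\ref{eq:pi1}), $T_\Delta$ is good.
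\end{proof}

\begin{prop}\label{prop:two}
Let $k=2$. For every $\rho$, there are a $\rho$-approximation $g$ to $f$ and a closed discrete set $P\subset e-\{0\}$, meeting each radius at most once, such that:
\begin{enumerate}
\item over $e-P$, the map $g$ is a product projection with fiber $S^1$;
\item the open cylinder of $g$ is a four-manifold without boundary, in which the radial ray $\{sp\mid 1\leq s<1/|p|\}$ is locally flat for each $p\in P$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\iota$ be as in Lemma \ref{lem:graph}, and let $H_\Delta\subset Q_{U_\Delta}$ be the compact submanifold bounded by $T_\Delta$. The set $\Gamma-\partial\Delta$ is connected and is not relatively compact in $e$. So $\iota((\Gamma-\partial\Delta)\times S^1)$, which misses $T_\Delta$, lies outside $H_\Delta$. It follows that $\intr H_\Delta$ is a component of $Q-\iota(\Gamma\times S^1)$. Different triangles give different components, since their frontiers differ.

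Choose points $p_\Delta\in\intr\Delta-\{0\}$, no two on the same radius of $e$, and let $P$ be the set of these points. Regard $\Delta$ as the linear cone on $\partial \Delta$ with vertex $p_\Delta$. Using a collar of $T_\Delta$ in $H_\Delta$, extend $\iota$ over $(\Delta-p_\Delta)\times S^1$. This gives an injective map
\[\bar\iota\colon(e-P)\times S^1\to Q,\]
which is an open embedding by invariance of domain. Hence $\bigcup H_\Delta$ is open in $Q$. It is also closed, being a locally finite union, so it equals $Q$.

Define $g\colon Q\to e$ to be the projection on the image of $\bar\iota$, and to send the rest of $H_\Delta$ to $p_\Delta$. Both $f$ and $g$ map $H_\Delta$ into $U_\Delta$. So $g$ is a $\rho$-approximation satisfying (1).

Over $e-P$, the open cylinder of $g$ is $(e-P)\times\R^2$. By Lemma \ref{lem:corner}, with $L=\{p_\Delta\}$, the cylinder of $g\colon H_\Delta\to\Delta$ is the cone on the closed three-manifold
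\[Y_\Delta=H_\Delta\cup_{T_\Delta}(\partial\Delta\times D^2).\]
Moreover, the segments from $p_\Delta$ to $\partial\Delta$ are cone lines. So (2) will follow once we show that $Y_\Delta\cong S^3$.

Write $U=U_\Delta$. Let $p\in D_\Delta$ be the knotted point if there is one, and any point otherwise. We compute in the original space $X$. The space $\widehat U-p$ is the union of the open sets $Q_U\times(0,1)$ and $\widehat{U-p}$, which meet in $Q_{U-p}\times(0,1)$. By (\ref{eq:pi1}), the homomorphism $\pi_1(Q_{U-p})\to\pi_1(U-p)$ is onto, with kernel generated by the fiber class $\lambda$. Van Kampen's theorem and Lemma \ref{lem:tori} now give
\[\pi_1(\widehat U-p)\cong\pi_1(Q_U)/\langle\!\langle\lambda\rangle\!\rangle\cong\pi_1(H_\Delta)/\langle\!\langle\lambda\rangle\!\rangle\cong\pi_1(Y_\Delta).\]
The first group is trivial, by Lemma \ref{lem:homology}. So $Y_\Delta\cong S^3$ by the Poincar\'e conjecture.
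\end{proof}

\subsection{Four-manifolds}\label{subsec:main}
We can now carry out the induction.

\begin{thm}\label{thm:mainunder}
Let $X=Z\cup_fK$ be an admissible presentation. For every $\epsilon>0$ there are a compact smooth four-manifold $Z^*$, with $\partial Z^*=\partial X$ and collar $\mathcal C$, and an $\epsilon$-equivalence $Z^*\to X$ that is the identity on $\mathcal C$.
\end{thm}
\begin{proof}
If $K$ is empty, then $X=Z$. Otherwise, by induction on the number of cells of $K$, it suffices to find for every $\epsilon$ an $\epsilon$-equivalence $X'\to X$, where $X'$ has an admissible presentation over $K'=K-e$. Admissibility is a property of the space. So, by Proposition \ref{prop:remove}, it is enough that $X'$ have an admissible presentation over $K$ whose map is a product projection over $e$ with fiber $S^{3-k}$.

If $k=0$, then $Q$ is closed and $\widehat e-e=Q\times(0,1)$. By Lemma \ref{lem:homology}, $Q$ is a simply connected homology sphere. So $Q\cong S^3$, and we take $X'=X$.

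If $k=1$ or $3$, we apply Proposition \ref{prop:odd} and Lemma \ref{lem:perturb}.

If $k=2$, take $g$ and $P$ from Proposition \ref{prop:two}, and let $X'=Z\cup_gK$. For small $\rho$, Lemma \ref{lem:perturb} shows that $X'$ is admissible and gives an $\epsilon$-equivalence $X'\to X$. It remains to remove the points of $P$.

For $p\in P$, let $b_p\subset D^2$ be the radial segment from $p$ to the unit circle, and let $a_p=\Phi(b_p)\subset K$. Since $P$ is closed and discrete in $e$, the diameters of the $b_p$ tend to zero, and hence so do those of the $a_p$. Lemma \ref{lem:rays}, applied to $(D^2,\partial D^2)$ and the $b_p$, gives a self-map of $D^2$ that is the identity on the boundary. It descends to a map $c_0\colon K\to K$. The same lemma, applied to $(X',K')$ and the $a_p$, gives a map $c\colon X'\to X'$.

Both $c$ and the map $X'\to Z\cup_{c_0g}K$ induced by $c_0$ are surjections of compact Hausdorff spaces. They have the same point preimages: each collapses every arc $a_p$ to its endpoint in $K'$, and makes no other identifications. Therefore
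\[X'\cong Z\cup_{c_0g}K.\]
Over $e$, the map $c_0g$ is the restriction of $g$ over $e-\bigcup a_p$, followed by a homeomorphism $e-\bigcup a_p\to e$. It is thus a product projection with fiber $S^1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cylinder}]
The presentation $M=Z\cup_fK$ is admissible. If $M$ is closed, then Theorems \ref{thm:mainunder} and \ref{thm:alpha} give a homeomorphism from a smooth manifold to $M$.

If $M$ has boundary, glue the $\epsilon$-equivalence $Z^*\to M$ to the identity map of a second copy of $M$. This gives an $\epsilon$-equivalence
\[Z^*\cup_{\partial M}M\to M\cup_{\partial M}M\]
of closed manifolds. It is the identity on a bicollar of $\partial M$ that does not depend on $\epsilon$. By Theorem \ref{thm:alpha}, for small $\epsilon$ there is a homeomorphism as close to it as we please.

An embedding of an open subset of a manifold that is sufficiently close to the inclusion can be deformed, with compact support, to the inclusion on a given compact subset \cite[Theorem 5.1]{EK}. So we may assume that the homeomorphism is the identity near $\partial M$. It then restricts to a homeomorphism $Z^*\to M$.
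\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Smooth manifolds are triangulable, and so are CW complexes. Conversely, let $M$ be a four-manifold with a CW structure. We may assume that $M$ is connected. Connected noncompact four-manifolds are smoothable \cite{Quinn}, \cite[Section 8.2]{FQ}, so we may also assume that $M$ is compact. It is then a finite complex of dimension four.

Let $K$ be the $3$-skeleton. The open $4$-cells are open subsets of $M$ homeomorphic to $\R^4$, so $\partial M\subset K$. Attach an external collar $\partial M\times[0,1]$ to $M$, which does not change its homeomorphism type. The result is $Z\cup_fK$, where $Z$ is the disjoint union of $\partial M\times[0,1]$ and one closed four-ball for each $4$-cell. The map $f$ consists of the inclusion $\partial M\times\{0\}\to K$ and the attaching maps of the $4$-cells. Since $K$ now lies in the interior, Theorem \ref{thm:cylinder} applies.
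\end{proof}

The manifolds of Corollary \ref{cor:e8} are not smoothable, so that corollary is immediate. Corollary \ref{cor:cobordism} follows because $W$ is smoothable and smooth structures on three-manifolds are unique. For its last sentence, remove a ball from the interior of a smoothing of the contractible manifold.

We end with two examples. The first shows that (A2) cannot be dropped from Theorem \ref{thm:mainunder}. The second shows that knotted points occur, so that Proposition \ref{prop:odd} has no direct analogue for $k=2$.

\begin{examp}
Let $Z$ be the $E_8$ plumbing, let $K$ be a point, and let $X=Z/\partial Z$. This is a finite simplicial complex, homotopy equivalent to the $E_8$-manifold, and it satisfies (A1) everywhere. It fails (A2) at the cone point, whose link is the Poincar\'e sphere. By Rokhlin's theorem, no closed smooth four-manifold is homotopy equivalent to $X$.
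\end{examp}

\begin{examp}
Let $H$ be the exterior of a nontrivial knot in $S^3$. Define $g\colon H\to D^2$ by sending a collar $\partial H\times(0,1]$ to $D^2-\{0\}$ as a circle bundle whose fibers are meridians, and sending the rest of $H$ to $0$. By Lemma \ref{lem:corner}, $\Cyl(g)$ is a four-ball in which $D^2$ is the cone on the knot. The preimage of every neighborhood of $0$ contains a copy of $H$, so $0$ is a knotted point.
\end{examp}

\begin{thebibliography}{99}
\bibitem{AM} S. Akbulut and J. D. McCarthy, \emph{Casson's invariant for oriented homology 3-spheres}, Mathematical Notes 36, Princeton University Press, 1990.
\bibitem{Armentrout} S. Armentrout, \emph{Cellular decompositions of 3-manifolds that yield 3-manifolds}, Mem. Amer. Math. Soc. 107 (1971).
\bibitem{Bredon} G. E. Bredon, \emph{Sheaf theory}, second edition, Graduate Texts in Mathematics 170, Springer, 1997.
\bibitem{BL} J. L. Bryant and R. C. Lacher, \emph{Mapping cylinder neighborhoods of one-complexes in four-space}, Trans. Amer. Math. Soc. 164 (1972).
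\bibitem{CF} T. A. Chapman and S. Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979).
\bibitem{Donaldson} S. K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).
\bibitem{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).
\bibitem{FW} S. C. Ferry and S. Weinberger, \emph{Curvature, tangentiality, and controlled topology}, Invent. Math. 105 (1991).
\bibitem{Freedman} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem{FQ} M. H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.
\bibitem{GS} D. E. Galewski and R. J. Stern, \emph{Classification of simplicial triangulations of topological manifolds}, Ann. of Math. 111 (1980).
\bibitem{Hatcher} A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.
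\bibitem{Husch} L. S. Husch, \emph{Approximating approximate fibrations by fibrations}, Canad. J. Math. 29 (1977).
\bibitem{Jaco} W. Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional Conference Series 43, Amer. Math. Soc., 1980.
\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Annals of Mathematics Studies 88, Princeton University Press, 1977.
\bibitem{LW} R. C. Lacher and A. Wright, \emph{Mapping cylinders and 4-manifolds}, in Topology of manifolds (Athens, Georgia, 1969), Markham, 1970.
\bibitem{ManolescuPin} C. Manolescu, \emph{Pin(2)-equivariant Seiberg-Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. 29 (2016).
\bibitem{ManolescuLectures} C. Manolescu, \emph{Lectures on the triangulation conjecture}, Proceedings of the G\"okova Geometry-Topology Conference 2015.
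\bibitem{Matumoto} T. Matumoto, \emph{Triangulation of manifolds}, Proc. Sympos. Pure Math. 32, Part 2, Amer. Math. Soc., 1978.
\bibitem{McMillan} D. R. McMillan, Jr., \emph{Acyclicity in three-manifolds}, Bull. Amer. Math. Soc. 76 (1970).
\bibitem{Moise} E. E. Moise, \emph{Geometric topology in dimensions 2 and 3}, Graduate Texts in Mathematics 47, Springer, 1977.
\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs 3, Amer. Math. Soc., 2007.
\bibitem{Perelman} G. Perelman, arXiv:math/0211159, math/0303109 and math/0307245.
\bibitem{Quinn} F. Quinn, \emph{Ends of maps. III: dimensions 4 and 5}, J. Differential Geom. 17 (1982).
\bibitem{Siebenmann} L. C. Siebenmann, \emph{Approximating cellular maps by homeomorphisms}, Topology 11 (1972).
\bibitem{Smale} S. Smale, \emph{A Vietoris mapping theorem for homotopy}, Proc. Amer. Math. Soc. 8 (1957).
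\bibitem{Stoffregen} M. Stoffregen, \emph{A remark on Pin(2)-equivariant Floer homology}, arXiv preprint, 2016.
\bibitem{Wright} A. Wright, \emph{Mappings from 3-manifolds onto 3-manifolds}, Trans. Amer. Math. Soc. 167 (1972).
\end{thebibliography}
\end{document}
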